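\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}

\title[Doubling the nibble exponent]{Doubling the nibble exponent: New bounds on nearly perfect matchings in hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In an $n$-vertex, $D$-regular, linear, $(k+1)$-uniform hypergraph, the R\"odl Nibble finds a matching that misses about $nD^{-1/k}$ vertices. The best earlier improvement raised the exponent by $\Theta(k^{-3})$. We prove that the exponent $1/k$ can be replaced by $\min\{1/2,\,2/(k-1)\}-o(1)$, which at least doubles it for every $k\ge4$. We also show that the leftover bound of Gould and Kelly, which they believe to be the limit of the nibble, remains true when all hypotheses on the second half of the codegree sequence are dropped.

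The proof is non-constructive. We show that the set covered halfway through a random greedy matching process is close in relative entropy to a uniformly random set, and we then couple two runs so that they cover almost complementary sets. We give applications to Steiner systems and Latin squares, and we explain why a larger exponent would have consequences for locally correctable codes.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \emph{matching} in a hypergraph is a family of pairwise disjoint edges, and its \emph{leftover} is the set of vertices that it misses. R\"odl's solution~\cite{R} of the Erd\H{o}s--Hanani problem, as generalised by Frankl and R\"odl~\cite{FR} and by Pippenger, shows that a nearly regular uniform hypergraph with small codegrees has a matching whose leftover is a vanishing proportion of the vertices. Many packing problems are special cases of this theorem, so it is important to know how small the leftover can be made.

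The general bounds obtained so far come from the R\"odl Nibble, and they lie at, or only slightly beyond, the point where a random set of the size of the leftover stops spanning many edges. In this paper we give a different method, which goes well past that point.

\subsection{The nibble barrier and previous results}

We follow the notation of Gould and Kelly~\cite{GK}. Hypergraphs may have repeated edges. A hypergraph $H$ is \emph{$(n,D,\eps)$-regular} if it has $n$ vertices and all degrees are $(1\pm\eps)D$. We write $C_j(H)$ for the largest number of edges containing a set of $j$ vertices, and call $H$ \emph{linear} if $C_2(H)\le1$. In a hierarchy, $a\ll b$ means that $a$ is sufficiently small in terms of $b$.

Let $H$ be $(k+1)$-uniform, $D$-regular and linear. A random set of density $p$ induces degrees of about $Dp^k$, so the nibble runs out of edges near $p=D^{-1/k}$. Alon, Kim and Spencer~\cite{AKS} proved that a leftover of size $nD^{-1/k+o(1)}$ is attainable, and asked whether this is tight. Kostochka and R\"odl~\cite{KR} extended the bound to $C_2(H)\le D_2$, with $D/D_2$ in place of $D$. Kang, K\"uhn, Methuku and Osthus~\cite{KKMO} showed that it is not tight for $k\ge3$, provided that $D$ is not too small in terms of $n$. By augmenting the matching that the nibble produces, they raised the exponent to $1/k+\Theta(k^{-3})$.

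Vu~\cite{Vu} found that higher codegrees allow the nibble to run for longer. The strongest theorem of this type is the following.

\begin{theorem}[Gould and Kelly~{\cite[Theorem 1.4]{GK}}]\label{thm:GK}
Let $1/D\ll1/A\ll\gamma\ll1/k\le1$. Let $H$ be $(k+1)$-uniform and $(n,D,\eps)$-regular, with $C_j(H)\le D_j$ for numbers $D_2\ge\dots\ge D_{k+1}$. If
\[
1\le B\le\min\Big\{\sqrt{D/D_2},\ \min_{4\le j\le k+1}(D/D_j)^{1/(j-1)},\ 1/\eps\Big\},
\]
then some matching of $H$ misses at most $nB^{-1+\gamma}\log^AD$ vertices.
\end{theorem}

Gould and Kelly give a heuristic argument that each term in this minimum is an obstacle for the nibble. This leaves the question of whether they are also obstacles to the existence of matchings.

\subsection{Our main results}

Our first theorem concerns the question of Alon, Kim and Spencer.

\begin{theorem}\label{thm:pair}
Let $k\ge5$ and $0<\gamma<1$, and let $1/D\ll1/A\ll\gamma,1/k$. Let $H$ be $(k+1)$-uniform and $(n,D,\eps)$-regular, with $C_2(H)\le D_2$. If
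\[
1\le B\le\min\big\{(D/D_2)^{2/(k-1)},\ 1/\eps\big\},
\]
then some matching of $H$ misses at most $nB^{-1+\gamma}\log^AD$ vertices.
\end{theorem}

Our second theorem removes the second half of the codegree sequence from Theorem~\ref{thm:GK}. It also removes the factor $B^\gamma$.

\begin{theorem}\label{thm:half}
Let $k\ge2$ and $1/D\ll1/A\ll1/k$. Let $H$ be $(k+1)$-uniform and $(n,D,\eps)$-regular, with $C_j(H)\le D_j$ for $2\le j\le\lceil k/2\rceil+1$. If
\[
1\le B\le\min\Big\{\sqrt{D/D_2},\ \min_{4\le j\le\lceil k/2\rceil+1}(D/D_j)^{1/(j-1)},\ 1/\eps\Big\},
\]
then some matching of $H$ misses at most $nB^{-1}\log^AD$ vertices.
\end{theorem}

The inner minimum is absent when $k\le4$. Thus, for every $k\ge2$, a $D$-regular linear $(k+1)$-uniform hypergraph has a matching with leftover at most
\[
nD^{-\min\{1/2,\;2/(k-1)\}+o(1)}.
\]
In uniformities $5,6,7,8$, the nibble exponents $\frac14,\frac15,\frac16,\frac17$ become $\frac12,\frac12,\frac25,\frac13$. Neither theorem assumes any relation between $n$ and $D$.

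Our results concern only the size of the leftover. We do not obtain the pseudorandomness or colouring conclusions of~\cite{GK}, and the proof does not supply an efficient algorithm.

\subsection{Matchings and locally correctable codes}

A \emph{$(q,r,n)$-Steiner system} is an $r$-uniform hypergraph on $n$ vertices in which each $q$-set lies in exactly one edge. Take the edges of a $(2,k+1,n)$-Steiner system as the parity checks of a binary linear code. Each bit of a codeword is then the sum of $k$ other bits in $(n-1)/k$ disjoint ways, so the code is \emph{locally correctable with $k$ queries}.

Alrabiah and Guruswami~\cite{AG} proved that, for odd $k\ge5$, binary linear $k$-query locally correctable codes have dimension at most $n^{1-2/(k-1)+o(1)}$. See Lin~\cite{Lin} for recent work on even $k$. We do not know whether Theorem~\ref{thm:pair} is optimal. However, its exponent is the same as the one in this bound, and the two problems are linked as follows.

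\begin{prop}\label{prop:codes}
Let $k\ge5$ and $0<\lambda<1/2$. Suppose that Theorem~\ref{thm:pair} holds for this $k$ and for linear $H$, with $\lambda$ in place of $2/(k-1)$. Then the code of every $(2,k+1,n)$-Steiner system has dimension at most $n^{1-\lambda+o(1)}$.
\end{prop}

For $k\ge6$, we are not aware of any such bound with $\lambda>2/(k-1)$.

\subsection{Applications}

\subsubsection{Latin squares}
A Latin square of order $n$ colours the complete digraph with loops on $[n]$, by giving the arc $ij$ the symbol in cell $(i,j)$. Towards a conjecture of M\"uyesser~\cite{Mu}, Gould and Kelly~\cite[Theorem 1.11]{GK} proved the next statement with leftover $n^{3/5+o(1)}$. They suggested that about $\sqrt n$ might be possible.

\begin{theorem}\label{thm:triangles}
There is a constant $C$ such that, for large $n$, the digraph of every Latin square of order $n$ contains vertex-disjoint directed triangles which together repeat no colour and miss at most $\sqrt n\log^Cn$ vertices.
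\end{theorem}

\subsubsection{Designs}
A \emph{partite $(q,r,n)$-Steiner system} is an $r$-partite $r$-uniform hypergraph, with parts of size $n$, in which any $q$ vertices from different parts lie in exactly one edge.

\begin{theorem}\label{thm:steiner}
Fix $r>q\ge2$. Put $\lambda=\min\{\frac12,\frac2{r-2}\}$ if $q=2$, and $\lambda=\min\{\frac12,\frac{q-1}{\lfloor r/2\rfloor}\}$ if $q\ge3$. Every $(q,r,n)$-Steiner system, partite or not, has a matching missing at most $n^{1-\lambda+o(1)}$ vertices.
\end{theorem}

The corresponding value in~\cite[Theorems 1.14 and 1.15]{GK} is $\min\{\frac12,\frac{q-1}{r-1}\}$, so Theorem~\ref{thm:steiner} is stronger whenever $q<(r+1)/2$. For example, any four mutually orthogonal Latin squares of order $n$ have a common partial transversal with $n-n^{1/2+o(1)}$ cells, whereas the nibble gives $n-n^{4/5+o(1)}$.

\subsection{Organisation of the paper}
Section~\ref{sec:sketch} outlines the argument, and Section~\ref{sec:prelim} collects notation and tools. The applications and Proposition~\ref{prop:codes} are deduced in Section~\ref{sec:apps}. Theorems~\ref{thm:pair} and~\ref{thm:half} are proved together in Sections~\ref{sec:process}--\ref{sec:finish}.

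\section{Sketch of the proof of Theorems~\ref{thm:pair} and~\ref{thm:half}}\label{sec:sketch}

We ignore logarithms and the factor $B^\gamma$ in this section. Run a random greedy matching process until about half of the vertices are covered, and let $Y$ be the covered set. We show that $Y$ has relative entropy at most about $n/B^2$ with respect to a uniformly random set $U$. By Marton's transportation inequality, $Y$ and $U$ can be coupled so that they differ in about $n/B$ vertices. The complement of $U$ is also uniform, so we may couple a second run with it. The two matchings then almost partition the vertex set. Neither run comes near the stage at which edges become scarce.

The entropy bound starts from Yau's relative entropy method~\cite{Yau}. Adding random edges lowers the relative entropy at a rate $\cE$, which measures how much the likelihood of a set changes when an \emph{edge} is added to it. The entropy itself is controlled by the analogous quantity $\cI$ for adding a \emph{vertex}. These quantities can be very different. For instance, the uniform distribution on the binary span of the edges is unchanged by adding an edge, but it may be very sensitive to adding a vertex.

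The main step shows that $\cE$ does control $\cI$ once we apply noise of density $s\approx1/B$ to $Y$. Suppose that an edge $e\ni v$ is disjoint from $Y$, and that the noise happens to insert half of $e\setminus\{v\}$. Outside $v$, the same noisy set would arise if $e$ were covered and the noise deleted the other half. If adding $e$ hardly changes the likelihood, then these two explanations are comparably likely, so the noisy set says little about $v$. For this to work, the noise only has to contain \emph{halves} of edges, whereas the nibble needs whole edges in its leftover. This is the source of the factor two. Using alternating trees in place of single edges improves the exponent from $1/\lceil k/2\rceil$ to $2/(k-1)$.

Finally, a direct calculation shows that noise of density $\log^{-4}D$ removes almost all of the relative entropy. Since so little noise suffices, $\cE$ must be much larger than the relative entropy. The relative entropy therefore decays quickly to about $n/B^2$.

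Several ingredients have precedents. Splitting a constraint into two halves is the idea behind the bound of Kerenidis and de Wolf~\cite{KdW} for locally decodable codes, and behind Kikuchi graphs~\cite{WEM,GKM}. Chaining parity checks is due to Kothari and Manohar~\cite{KM}, who also predicted the exponent $2/(k-1)$ for codes. Our trees are relatives of the augmenting stars of~\cite{KKMO}. For earlier analyses of random greedy matching, see~\cite{BB,KSW}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are natural. Outside Section~\ref{sec:apps}, implicit constants depend only on $k$ and $\gamma$. We write $V=V(H)$ and identify subsets of $V$ with points of $\{0,1\}^V$. Let $Q_t$ be the product measure in which each coordinate equals $1$ with probability $t$.

For the rest of this section, fix $t\in[1/4,1/2]$ and write $Q=Q_t$, with $Q(1)=t$ and $Q(0)=1-t$. Norms and inner products are those of $L^2(Q)$. A \emph{density} is a function $f>0$ with $\E_Qf=1$. The relative entropy of the measure $fQ$ with respect to $Q$ is $\Ent f=\E_Q[f\log f]$.

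For $\alpha\in\{0,1\}^S$, let $y^\alpha$ be $y$ overwritten by $\alpha$ on $S$. We write $y^{S\to a}$ when $\alpha$ is constantly $a$, and $y\oplus u$ for $y$ with coordinate $u$ flipped. Put
\[
\nabla_SG(y)=G(y^{S\to1})-G(y^{S\to0}),\qquad
\osc_SG(y)=\max_{\alpha,\beta\in\{0,1\}^S}|G(y^\alpha)-G(y^\beta)|,
\]
and $\cI(G)=\sum_{v}\|\nabla_vG\|^2$. The operators $\Pi_vG=(y_v-t)\nabla_vG$ subtract from $G$ its average over coordinate $v$. They are commuting orthogonal projections.

For $G\ge0$ and $\alpha\in\{0,1\}^S$ we have
\begin{equation}\label{eq:fix}
\E_Q\,G(y^\alpha)\le4^{|S|}\,\E_QG.
\end{equation}
Changing one coordinate at a time and using~\eqref{eq:fix} gives, for any $G$ and $|S|=O(1)$,
\begin{equation}\label{eq:osc}
\|\osc_SG\|^2=O\Big(\sum_{u\in S}\|\nabla_uG\|^2\Big).
\end{equation}
For $G,G'\ge0$ and any finite measure, the triangle inequality in $L^2$ gives
\begin{equation}\label{eq:hell}
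\Big(\sqrt{\textstyle\int G}-\sqrt{\textstyle\int G'}\Big)^2\le\int\big(\sqrt G-\sqrt{G'}\big)^2.
\end{equation}

\subsection{Tools}\label{sec:tools}
For $0<s\le1/2$, an \emph{$s$-noisy copy} $N$ of a random set $Y$ is obtained by resampling each coordinate from $Q$, independently with probability $s$. Thus
\[
\PP[N_u=b\mid Y]=Q(b)\,\kappa(Y_u,b),\qquad\text{where}\quad
\kappa(a,b)=s+(1-s)\frac{\one[a=b]}{Q(b)}\in[s,4].
\]
Given a density $f$, we use $\PP$ and $\E$ for the pair $(Y,N)$ when $Y$ has law $fQ$, and we use $\PP_Q$ and $\E_Q$ when $Y$ has law $Q$. Under $\PP_Q$, the pairs $(Y_u,N_u)$ are independent and $N$ has law $Q$. Under $\PP$, the density of $N$ is
\[
g=T_sf=\E_Q[f(Y)\mid N],\qquad\text{where}\quad T_s=\prod_v(I-s\Pi_v).
\]
For $v\in V$ and $a\in\{0,1\}$, put $g_v^a=\E_Q[f(Y^{v\to a})\mid N]$ and $\Gamma_v=\sqrt{g_v^1}-\sqrt{g_v^0}$. These functions do not depend on $N_v$, and $g$ lies between $g_v^0$ and $g_v^1$. Together with~\eqref{eq:hell}, this gives
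\begin{equation}\label{eq:gamma}
|\nabla_v\sqrt g|\le|\Gamma_v|\qquad\text{and}\qquad\|\Gamma_v\|\le\|\nabla_v\sqrt f\|.
\end{equation}

\begin{lemma}\label{lem:integral}
For every density $f$ and $0<\sigma\le1/2$,
\[
\Ent f\le\Ent T_\sigma f+O\Big(\int_0^\sigma\log(2/s)\,\cI\big(\sqrt{T_sf}\big)\,ds\Big).
\]
\end{lemma}

\begin{proof}
With $g=T_sf$ we have $\partial_sg=-(1-s)^{-1}\sum_v\Pi_vg$, and so
\[
-\frac{d}{ds}\Ent g=\frac{t(1-t)}{1-s}\sum_v\E_Q[\nabla_vg\cdot\nabla_v\log g].
\]
If $a\ge b>0$, then $(a-b)\log(a/b)\le(4+\log(a/b))(\sqrt a-\sqrt b)^2$, as follows from $\log z\le z-1$ with $z=\sqrt{a/b}$. Since $\kappa\in[s,4]$, flipping one coordinate changes $g$ by a factor of at most $4/s$. Integrating over $s$ proves the lemma.
\end{proof}

We also use the chain rule for relative entropy, and the fact that the relative entropy of a Bernoulli$(p)$ variable with respect to a Bernoulli$(t)$ variable lies between $2(p-t)^2$ and $(p-t)^2/(t(1-t))$. Beyond this, we need two published results.

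\begin{theorem}[Marton~\cite{Ma}]\label{thm:marton}
For every density $f$ there is a coupling of $Y\sim fQ$ and $U\sim Q$ with $\E|Y\triangle U|\le\sqrt{n\Ent(f)/2}$.
\end{theorem}

\begin{theorem}[Kim and Vu~\cite{KV}]\label{thm:KV}
Let $P$ be a multilinear polynomial of degree at most $K$, with non-negative coefficients, in $m$ independent indicator variables. Let $\partial_UP$ be its derivative with respect to all variables in a set $U$. Put $E'=\max_U\E\,\partial_UP$ and $E''=\max_{U\ne\emptyset}\E\,\partial_UP$. Then, for $\lambda>1$,
\[
\PP\big[|P-\E P|>(8\lambda)^K\sqrt{K!\,E'E''}\big]\le2e^2m^{K-1}e^{-\lambda}.
\]
\end{theorem}

\section{Applications}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm:triangles}]
In~\cite[Section 5.2]{GK}, Gould and Kelly construct a $6$-uniform hypergraph whose vertices are the $n$ vertices of the digraph and some of its colours, and whose edges record the vertices and colours of rainbow directed triangles. They show that its degrees are $(1\pm10n^{-1/2})n^2$, that $C_2,C_3\le3n$, and that $C_4\le6$. Apply Theorem~\ref{thm:half} to it with $k=5$, $D=n^2$ and $B=\sqrt n/10$.
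\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
The system is regular of degree $D=\Theta(n^{q-1})$, and $D/C_j=\Theta(n^{\min\{j,q\}-1})$ for $2\le j\le r$. Put $k=r-1$, so that $\lceil k/2\rceil=\lfloor r/2\rfloor$. We may take $B=\Theta(n^\lambda)$, in Theorem~\ref{thm:pair} if $q=2$ and $r\ge6$, and in Theorem~\ref{thm:half} otherwise.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:codes}]
We use a covering argument, as in~\cite{AG}. By Chernoff's inequality, at least half of the sets $U\subseteq V$ induce a $(|U|,D,n^{-1/2}\log n)$-regular hypergraph, where $D=2^{-k}(n-1)/k$. Apply the hypothesis with $B=D^\lambda$. Each such $U$ is then within Hamming distance $m=n^{1-\lambda+o(1)}$ of the vertex set of a matching, and hence of the binary span of the edges. If the code has dimension $d$, this span has $2^{n-d}$ elements. Therefore $2^{n-d}(n+1)^m\ge2^{n-1}$, which gives the result.
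\end{proof}

\section{The random greedy process}\label{sec:process}

From now on, $H$ and $B$ satisfy the hypotheses of Theorem~\ref{thm:pair} or Theorem~\ref{thm:half}. In the first case, let $L$ be the least integer with $2^L\ge1/\gamma$. In the second case, put $L=0$ and $\gamma=0$. Define
\begin{gather*}
K=k2^{L+1},\qquad c=4K+2,\qquad \ell=\log D,\qquad \rho=B^{-2},\\
s_0=B^{-1+\gamma}\ell^{c},\qquad \eta=\ell^4s_0,\qquad \sigma=\ell^{-4}.
\end{gather*}
We may assume that $A\ge c+5$. We may also assume that $B^{-1+\gamma}\ell^A\le1$, since otherwise the empty matching suffices. Hence $\eta\le1/\ell$ and $s_0\le\sigma$. In both cases,
\[
1/D\le D_2/D\le\rho\le\ell^{-c}.
\]

\subsection{Description of the process}
Let $E^+$ consist of the edges of $H$ and all singletons $\{v\}$. Unless stated otherwise, sums over $e$ range over $E^+$. Give each edge of $H$ the weight $x_e=(1-\eta)/D$, and choose the weights of the singletons so that
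\[
\sum_{e\ni v}x_e=1\qquad\text{for all }v\in V.
\]
Since $\eps\le\eta/2$, we have $\eta/2\le x_{\{v\}}\le3\eta/2$. The singletons play a role similar to that of the waste vertices in~\cite{AKS,GK}. Put $x_{uv}=\sum_{e\supseteq\{u,v\}}x_e$ for $u\ne v$, and $x_{vv}=0$. Then $x_{uv}\le\rho$ and $\sum_ux_{uv}\le k$.

For $0\le t\le1/2$, define
\[
Z_S(y,t)=\prod_{u\in S}\frac{1-y_u}{1-t},\qquad d_v(y,t)=\sum_{e\ni v}x_eZ_{e\setminus\{v\}}(y,t).
\]
The process $(Y_t)_{0\le t\le1/2}$ is the continuous-time Markov chain which starts at $Y_0=\emptyset$ and adds each $e\in E^+$ at rate $x_eZ_e(Y_t,t)$. This rate is zero if $e$ meets $Y_t$, so the sets added are pairwise disjoint.

We will use two consequences of the bound $x_{uv}\le\rho$. First, changing one coordinate of $y$ changes $d_v$ by $O(\rho)$. Second, if $|S|=O(1)$ and $y$ vanishes on $S$, then
\begin{equation}\label{eq:rate}
\sum_{e:\,e\cap S\ne\emptyset}x_eZ_e(y,t)=\frac1{1-t}\sum_{u\in S}d_u(y,t)+O(\rho).
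\end{equation}

\subsection{Local averages}
Call a finite family of sets $S_i\subseteq V$ with weights $w_i\ge0$ \emph{diffuse} if
\[
|S_i|=O(1),\qquad\sum_iw_i=O(1),\qquad w(u):=\sum_{i:\,u\in S_i}w_i=O(\rho)\quad\text{for all }u.
\]
For fixed $v$, the sets $e\setminus\{v\}$ with $e\ni v$, weighted by $x_e$, form a diffuse family. So do the sets $\{u\}$, weighted by $x_{uv}$.

\begin{lemma}\label{lem:local}
Let $(S_i,w_i)$ be diffuse, and let $G_i$ be functions, bounded by $O(1)$, that depend only on the coordinates in $S_i$. For $0\le t\le1/2$,
\[
\E\Big(\sum_iw_i\big(G_i(Y_t)-\E_{Q_t}G_i\big)\Big)^2=O(\rho).
\]
In particular, $\E(d_v(Y_t,t)-1)^2=O(\rho)$ for every $v$.
\end{lemma}

\begin{proof}
Each $G_i$ is a linear combination, with bounded coefficients, of the functions $Z_S(\cdot,t)$ for $S\subseteq S_i$. These functions have $Q_t$-mean $1$. It therefore suffices to bound $\E F_t^2$ for processes of the form
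\[
F_\tau=\sum_iw_ic_i\big(Z_{S_i}(Y_\tau,\tau)-1\big),
\]
where the family is diffuse and the $c_i=O(1)$ are constants.

We have $F_0=0$. By~\eqref{eq:rate}, the drift of $Z_S(Y_\tau,\tau)$ is
\[
Z_S\cdot\Big(\frac{|S|}{1-\tau}-\sum_{e:\,e\cap S\ne\emptyset}x_eZ_e\Big)=O\Big(\rho+\sum_{u\in S}|d_u-1|\Big).
\]
Adding $e$ changes $F$ by $O(\sum_{u\in e}w(u))=O(\rho)$. So the predictable quadratic variation of the martingale part of $F$ grows at rate
\[
O\Big(\rho\sum_ex_e\sum_{u\in e}w(u)\Big)=O\Big(\rho\sum_uw(u)\Big)=O(\rho).
\]
Put $m(\tau)=\max_u\E(d_u(Y_\tau,\tau)-1)^2$. By Cauchy--Schwarz,
\begin{equation}\label{eq:gronwall}
\E F_t^2=O\Big(\rho+\int_0^tm(\tau)\,d\tau\Big).
\end{equation}
Each $d_v-1$ is itself a process of this form. Gr\"onwall's inequality thus gives $m=O(\rho)$ on $[0,1/2]$, and~\eqref{eq:gronwall} completes the proof.
\end{proof}

\subsection{Entropy dissipation}
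For $t\in[1/4,1/2]$, let $f_t$ be the density of $Y_t$ with respect to $Q=Q_t$. It is positive because of the singletons. Put $h(t)=\Ent f_t$, and define
\[
\cE(G)=\sum_{e\in E^+}x_e\|\nabla_eG\|^2.
\]
The singleton terms alone give
\begin{equation}\label{eq:singletons}
\cE(G)\ge\tfrac\eta2\,\cI(G).
\end{equation}
The first part of the next proof is Yau's inequality~\cite{Yau}, in the form used by Jara and Menezes~\cite[Lemma A.1]{JM}.

\begin{lemma}\label{lem:dissipation}
For $t\in[1/4,1/2]$, we have $h'(t)\le-\cE(\sqrt{f_t})+h(t)+O(\rho n)$.
\end{lemma}

\begin{proof}
Write $f=f_t$, $Y=Y_t$ and $\chi_u=Y_u-t$. For every $G$ we have $\E_Q[Z_eG]=\E_Q\,G(y^{e\to0})$. The forward equation therefore gives
\[
h'(t)=\sum_ex_e\,\E_Q\Big[f(y^{e\to0})\log\frac{f(y^{e\to1})}{f(y^{e\to0})}\Big]-\sum_u\frac{\E\chi_u}{t(1-t)},
\]
where the last sum comes from $\partial_t\log Q_t$. For $a,b>0$,
\[
a\log(b/a)\le2\sqrt a(\sqrt b-\sqrt a)=b-a-(\sqrt b-\sqrt a)^2.
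\]
Moreover $\E_Qf(y^{e\to1})=\E\prod_{u\in e}(Y_u/t)$ and $\E_Qf(y^{e\to0})=\E Z_e(Y,t)$. Hence
\[
h'(t)+\cE(\sqrt f)\le\sum_ex_e\,\E\Big[\prod_{u\in e}\Big(1+\frac{\chi_u}t\Big)-\prod_{u\in e}\Big(1-\frac{\chi_u}{1-t}\Big)\Big]-\sum_u\frac{\E\chi_u}{t(1-t)}.
\]
Expand the products. The constant terms cancel, and so do the linear terms, because $\sum_{e\ni u}x_e=1$.

Order $V$, and group the remaining monomials by their last vertex. The right side becomes $\sum_v\E[\chi_vW_v]$, where $W_v=\sum_{e\ni v}x_eG_{e,v}(Y)$. Here $G_{e,v}$ is bounded, has $Q$-mean zero, and depends only on the vertices of $e$ preceding $v$. By Lemma~\ref{lem:local}, $\E W_v^2=O(\rho)$. Put $m_v=\E[\chi_v\mid(Y_u)_{u<v}]$. The chain rule gives $2\sum_v\E m_v^2\le h(t)$. Therefore
\[
\sum_v\E[\chi_vW_v]=\sum_v\E[m_vW_v]\le\sum_v\big(\E m_v^2+\E W_v^2\big)\le h(t)+O(\rho n).\qedhere
\]
\end{proof}

\subsection{Entropy after heavy noise}

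\begin{lemma}\label{lem:heavy}
For $t\in[1/4,1/2]$, we have $\Ent T_\sigma f_t=O(\sigma^{-2k}\rho n)$.
\end{lemma}

\begin{proof}
Let $N$ be a $\sigma$-noisy copy of $Y_t$. The \emph{history} $\omega$ is the set of pairs $(e,\tau)$ such that $e$ was added at time $\tau\le t$. With respect to counting measure on families of disjoint members of $E^+$ and Lebesgue measure on their times, $\omega$ has density
\[
p(\omega)=\prod_{(e,\tau)\in\omega}\frac{x_e}{(1-\tau)^{|e|}}\cdot\exp\Big(-\int_0^t\sum_ex_eZ_e(Y_r,r)\,dr\Big).
\]
Fix $v$. Obtain $\omega'$ from $\omega$ by deleting the pair that covers $v$, if there is one. Let $Y'_r$ be the set covered by $\omega'$ at time $r$. It differs from $Y_r$ in $O(1)$ coordinates.

Given $\omega'$, the history is either $\omega'$ itself, or $\omega'\cup\{(e,\tau)\}$ for some $\tau\le t$ and some $e\ni v$ disjoint from $Y'_t$. For such a pair, \eqref{eq:rate} gives
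\[
\frac{p(\omega'\cup\{(e,\tau)\})}{p(\omega')}
=\frac{x_e}{(1-\tau)^{|e|}}\exp\Big(\int_\tau^t\sum_{e':\,e'\cap e\ne\emptyset}x_{e'}Z_{e'}(Y'_r,r)\,dr\Big)
=\frac{x_e\,(1+O(\xi_e))}{(1-t)^{|e|}},
\]
where $\xi_e=\rho+\sum_{u\in e}\int_0^t|d_u(Y_r,r)-1|\,dr$. Note that $\xi_e=O(1)$ always, and that $\E\xi_e^2=O(\rho)$ by Lemma~\ref{lem:local}.

Let $\Theta$ be the conditional odds of the event $v\in Y_t$, given $\omega'$ and $(N_u)_{u\ne v}$. Put
\[
\Lambda_e=\prod_{u\in e\setminus\{v\}}\frac{\kappa(1,N_u)}{\kappa(0,N_u)}=O(\sigma^{-k}).
\]
Integrating over $\tau$ and applying Bayes' rule, we find
\begin{align*}
\frac{1-t}t\,\Theta&=\sum_{e\ni v}x_eZ_{e\setminus\{v\}}(Y'_t,t)\,\Lambda_e\,(1+O(\xi_e))\\
&=\sum_{e\ni v}x_eZ_{e\setminus\{v\}}(Y_t,t)\,\Lambda_e+O\Big(\sigma^{-k}\sum_{e\ni v}x_e\xi_e\Big).
\end{align*}
In the second line we used that replacing $Y'_t$ by $Y_t$ affects terms of total weight $O(\rho)$.

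Given $Y_t$, the $N_u$ are independent, and $\kappa(1,N_u)/\kappa(0,N_u)$ has mean $1$ whenever $u\notin Y_t$. So the main sum has conditional mean $d_v(Y_t,t)$. Two of its terms are conditionally independent unless their edges share a vertex other than $v$, so its conditional variance is $O(\sigma^{-2k}\rho)$. By Lemma~\ref{lem:local},
\[
\E\Big(\Theta-\frac t{1-t}\Big)^2=O(\sigma^{-2k}\rho).
\]
The probability that $N_v=1$, given $\omega'$ and $(N_u)_{u\ne v}$, is $\sigma t+(1-\sigma)\Theta/(1+\Theta)$. This is within $|\Theta-t/(1-t)|$ of $t$. By Jensen's inequality,
\[
\E\big(\PP[N_v=1\mid(N_u)_{u<v}]-t\big)^2=O(\sigma^{-2k}\rho).
\]
The lemma now follows from the chain rule.
\end{proof}

\section{From edges to vertices}\label{sec:key}

This section proves the following comparison, which is the heart of the argument.

\begin{lemma}[Comparison Lemma]\label{lem:key}
For $t\in[1/4,1/2]$ and $s_0\le s\le\sigma$,
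\[
\cI\big(\sqrt{T_sf_t}\big)=O\big(\cE(\sqrt{f_t})+\rho n/s\big).
\]
\end{lemma}

Fix such $t$ and $s$ throughout the section. Write $f=f_t$, $g=T_sf$ and $\psi=\sqrt g$. Let $Y=Y_t$, and let $N$ be an $s$-noisy copy of $Y$.

\subsection{Alternating trees}
Let $\mathsf T$ be the complete rooted binary tree of depth $L$. A \emph{$v$-tree} $F$ assigns to each node $i$ of $\mathsf T$ an edge $e_i\in E(H)$ and a vertex $v_i\in e_i$, subject to three conditions:
\begin{itemize}
\item $v_i=v$ when $i$ is the root;
\item if $j,j'$ are the children of $i$, then $v_j,v_{j'}$ are distinct vertices of $e_i\setminus\{v_i\}$;
\item the sets $e_i\setminus\{v_i\}$ are pairwise disjoint and avoid $v$.
\end{itemize}
In the setting of Theorem~\ref{thm:half} we have $L=0$, so a $v$-tree is just an edge containing $v$. Put $W_F=\bigcup_i(e_i\setminus\{v_i\})$, so that $|W_F|\le K$. Give $F$ the weight
\[
w(F)=\big(k(k-1)\big)^{-(2^L-1)}\prod_ix_{e_i}.
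\]
The following properties hold.
\begin{itemize}
\item[(T1)] The $v$-trees have total weight $1-O(\eta+\rho)=1-O(1/\ell)$.
\item[(T2)] For each $u$, the $v$-trees with $u\in W_F$ have total weight $O(\rho)$.
\item[(T3)] For each $e\in E(H)$, the trees using $e$, over all roots $v$, have total weight $O(x_e)$.
\end{itemize}
For (T1) and (T2), choose the edges from the root downwards. The edges of $H$ at $v_i$ have total weight $1-O(\eta)$, and those containing a prescribed second vertex have total weight at most $\rho$. For (T3), choose the position of $e$ and work outwards from it.

Call a vertex of $W_F$ \emph{free} if it is none of the $v_i$. The edge $e_i$ has $k$ free vertices if $i$ is a leaf, and $k-2$ otherwise. Put $b_0=\lceil k/2\rceil$ and $b_1=\lfloor k/2\rfloor$. For each $F$, fix a partition of its free vertices into sets $S_F^0$ and $S_F^1$ with
\[
|S_F^a\cap e_i|=\begin{cases}b_a&\text{if $i$ is a leaf},\\ k-1-b_a&\text{otherwise.}\end{cases}
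\]
The next lemma is the only place where we need more about codegrees than $x_{uv}\le\rho$.

\begin{lemma}\label{lem:spread}
For every $v\in V$, $a\in\{0,1\}$ and non-empty $U\subseteq V$, summing over $v$-trees gives
\[
\sum_{F:\,U\subseteq W_F}w(F)\,s^{-|U\cap S_F^a|}=O(\ell^{-c}).
\]
\end{lemma}

\begin{proof}
We may assume that $|U|\le K$. There are then $O(1)$ possibilities for the sets $U_i=U\cap S_F^a\cap e_i$. Fix one, put $m=\sum_i|U_i|$, and let $w^*$ be the total weight of the corresponding trees. We must show that $w^*s^{-m}=O(\ell^{-c})$. If $m=0$, this follows from (T2). If $m\ge1$, then the bound
\begin{equation}\label{eq:goal}
w^*=O(B^{-m})
\end{equation}
would suffice, since $sB\ge B^\gamma\ell^c$.

In the setting of Theorem~\ref{thm:half}, we have $m\le\lceil k/2\rceil$ and $w^*\le C_{m+1}(H)/D\le B^{-m}$. For $m\le2$ this uses $C_{m+1}(H)\le D_2$. So~\eqref{eq:goal} holds.

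In the setting of Theorem~\ref{thm:pair}, put $\mu=(k-1)/2\ge2$. The edges through two prescribed vertices have total weight at most $B^{-\mu}$. Call a node $i$ \emph{marked} if $U_i\ne\emptyset$, and let $M$ be the number of marked nodes. The \emph{excess} of a marked node is $|U_i|-\mu$. With $\beta=b_a-\mu\in[0,1]$, the excess is at most $\beta$ at a leaf and at most $-\beta$ at any other node.

Consider the components of the forest induced in $\mathsf T$ by the marked nodes. In each component, the number of leaves of $\mathsf T$ exceeds the number of other nodes by at most one. It does so only if the component consists of a node and all of its descendants. Hence every component has total excess at most $1$. Call a component \emph{heavy} if its total excess is positive. A heavy component consists of a node and all of its descendants, and it contains a node with $|U_i|\ge2$.

Suppose first that every node is marked. Then $m-\mu M\le1$. Choosing edges from the root downwards gives $w^*=O(B^{-\mu M})=O(B^{1-m})$. Since $m\ge2^L\ge1/\gamma$, we obtain $w^*s^{-m}=O(B^{1-\gamma m}\ell^{-c})=O(\ell^{-c})$, as required.

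Otherwise, the top node of each heavy component has an unmarked parent. Let $p$ be the number of such parents. There are at most $2p$ heavy components, so $m-\mu M\le2p$. We choose the edges in the following order, each together with the vertices $v_j$ that it contains.

First treat each heavy component, starting at a node with $|U_i|\ge2$ and moving outwards within the component. Every edge chosen has two prescribed vertices: two vertices of $U_i$ for the first edge, and a vertex of $U_i$ and some $v_j$ for each later edge. Then treat the remaining nodes from the root downwards. Each marked node again has two prescribed vertices. So does each of the $p$ parents $i$, namely $v_i$ and the vertex $v_j$ of a child in a heavy component. Every other node contributes a factor $O(1)$. Thus
\[
w^*=O(B^{-\mu M-\mu p})=O(B^{-m+2p-\mu p})=O(B^{-m}),
\]
which is~\eqref{eq:goal}.
\end{proof}

We now attach three configurations to a $v$-tree $F$. Define $\alpha_F^0$ on $W_F\cup\{v\}$ to be $0$ at $v$, and to be the parity of the depth of $i$ on $e_i\setminus\{v_i\}$, where the root has depth $0$. Starting from $\alpha_F^0$, flip the edges $e_i$ one at a time in order of depth, and call the result $\alpha_F^1$. The configuration is constant on each edge at the moment that edge is flipped. So, by the triangle inequality and~\eqref{eq:fix},
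\begin{equation}\label{eq:telescope}
\E_Q\Big(\sqrt{f(y^{\alpha_F^1})}-\sqrt{f(y^{\alpha_F^0})}\Big)^2=O\Big(\sum_i\|\nabla_{e_i}\sqrt f\|^2\Big).
\end{equation}
The two configurations differ exactly at $v$ and at the free vertices. Hence $\alpha_F^a(v)=a$, and there is a configuration $\pi_F$ on $W_F$ which, for both values of $a$, differs from $\alpha_F^a$ exactly on $S_F^a$.

Let $\mathcal B_F^a$ be the event that $Y=\alpha_F^a$ and $N=\pi_F$ on $W_F$. Summing over $v$-trees, define
\[
R_v^a=\sum_Fw(F)\,\frac{\one[\mathcal B_F^a]}{\PP_Q[\mathcal B_F^a]}.
\]

\begin{lemma}\label{lem:count}
For every fixed $0<\delta<1$ and all $v$ and $a$,
\[
\E\big[(R_v^a+1)\,\one[|R_v^a-1|>\delta]\big]=O(\rho/\delta^2).
\]
\end{lemma}

\begin{proof}
Write $R=R_v^a$. We have
\[
\E[R\mid Y]=\sum_Fw(F)\frac{\one[Y=\alpha_F^a\text{ on }W_F]}{\PP_Q[Y=\alpha_F^a\text{ on }W_F]}=O(1).
\]
By (T1) and (T2), the family $(W_F,w(F))$ is diffuse and has total weight $1-O(1/\ell)$. Lemma~\ref{lem:local} and Chebyshev's inequality show that $|\E[R\mid Y]-1|\le\delta/2$, except with probability $O(\rho/\delta^2)$.

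Now condition on $Y$. The indicators $X_u=\one[N_u\ne Y_u]$ are independent, with means at most $s$. The term of $R$ belonging to $F$ is either zero or of the form
\[
O\big(w(F)s^{-|S_F^a|}\big)\prod_{u\in S_F^a}X_u\prod_{u\in W_F\setminus S_F^a}(1-X_u).
\]
Expanding the last product writes $R$ as a difference of two polynomials with non-negative coefficients and degree at most $K$, in $D^{O(1)}$ variables. In either polynomial, the contribution of $F$ to the expectation of the derivative $\partial_U$ is $O(w(F)s^{-|U\cap S_F^a|})$, and it is zero unless $U\subseteq W_F$. By (T1) and Lemma~\ref{lem:spread}, both polynomials have $E'=O(1)$ and $E''=O(\ell^{-c})$.

Theorem~\ref{thm:KV}, with $\lambda=\ell^2$, gives $|R-\E[R\mid Y]|=O(\ell^{2K-c/2})=O(1/\ell)$, except with probability at most $e^{-\ell^2/2}$. Outside this exceptional event, $R=O(1)$, and $|R-1|>\delta$ implies $|\E[R\mid Y]-1|>\delta/2$. The exceptional event contributes $O(1/D)=O(\rho)$, since $R\le D^{O(1)}$ always.
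\end{proof}

\subsection{A pointwise bound}
We next show that, apart from a controlled error, flipping one vertex changes $\psi$ by only a small proportion.

\begin{lemma}\label{lem:pointwise}
For every fixed $0<\delta\le1/24$, there are functions $\zeta_v\ge0$ such that
\[
(\nabla_v\psi)^2\le\delta g+\zeta_v\quad\text{everywhere},\qquad\text{and}\qquad
\sum_v\E_Q\zeta_v=O\big(\cE(\sqrt f)+\rho n/\delta^2\big).
\]
\end{lemma}

\begin{proof}
Recall $g_v^a$ and $\Gamma_v$ from Section~\ref{sec:tools}, and put $\tilde g_v^a=\E_Q[f(Y^{v\to a})R_v^a\mid N]$. Under $\PP_Q$ the pairs $(Y_u,N_u)$ are independent, so
\[
\tilde g_v^a=\sum_Fw(F)\,\frac{\one[N=\pi_F\text{ on }W_F]}{\PP_Q[N=\pi_F\text{ on }W_F]}\;\E_Q\big[f(Y^{\alpha_F^a})\mid N\big].
\]
The fraction here does not depend on $a$. It has mean $1$ and is independent of the coordinates outside $W_F$. Hence~\eqref{eq:hell}, \eqref{eq:telescope} and (T3) give
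\begin{equation}\label{eq:middle}
\sum_v\Big\|\sqrt{\tilde g_v^1}-\sqrt{\tilde g_v^0}\Big\|^2
=O\Big(\sum_v\sum_Fw(F)\sum_i\|\nabla_{e_i}\sqrt f\|^2\Big)=O\big(\cE(\sqrt f)\big).
\end{equation}

For $R\ge0$ we have $(\sqrt R-1)^2\le\min\{(R-1)^2,R+1\}$. Using~\eqref{eq:hell} again,
\[
\big(\sqrt{\tilde g_v^a}-\sqrt{g_v^a}\big)^2\le\E_Q\big[f(Y^{v\to a})(\sqrt{R_v^a}-1)^2\mid N\big]\le\delta^2g_v^a+r_v^a,
\]
where $r_v^a=\E_Q\big[f(Y^{v\to a})(R_v^a+1)\one[|R_v^a-1|>\delta]\mid N\big]$. Since $R_v^a$ does not depend on $(Y_v,N_v)$, Lemma~\ref{lem:count} gives
\[
\E_Qr_v^a\le4\,\E\big[(R_v^a+1)\one[|R_v^a-1|>\delta]\big]=O(\rho/\delta^2).
\]

Set $\zeta_v=6\big((\sqrt{\tilde g_v^1}-\sqrt{\tilde g_v^0})^2+r_v^0+r_v^1\big)$. By~\eqref{eq:middle}, these functions have the required total mean. As $g$ lies between $g_v^0$ and $g_v^1$, we have $g_v^a\le2g+2\Gamma_v^2$. Therefore
\[
\Gamma_v^2\le3\delta^2(g_v^0+g_v^1)+\zeta_v/2\le12\delta^2g+12\delta^2\Gamma_v^2+\zeta_v/2.
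\]
It follows that $\Gamma_v^2\le\delta g+\zeta_v$, and~\eqref{eq:gamma} finishes the proof.
\end{proof}

\subsection{Proof of the Comparison Lemma}
Summing Lemma~\ref{lem:pointwise} directly would leave an error of $\delta n$. We use it instead to obtain an error of $O(\delta)\cI(\psi)$, which can be absorbed into the left side.

\begin{proof}[Proof of Lemma~\ref{lem:key}]
For $v\in V$ and $a\in\{0,1\}$, define
\[
G_v^a(z)=\sum_ux_{uv}\one[z_u=a]\big(\psi(z\oplus u)-\psi(z)\big),
\qquad\mathcal G=\sum_{v,a}\|G_v^a\|^2.
\]
Let $0<\delta\le1/24$ be a constant to be chosen. The implicit constants in the three claims below do not depend on $\delta$.

\begin{claim}\label{cl:1}
$\cI(\psi)=O(\cE(\psi)+\mathcal G)$.
\end{claim}

Put $\mathcal K=\sum_{u,v}x_{uv}\|\nabla_u\nabla_v\psi\|^2$. Changing the coordinates of $e$ one at a time writes $\nabla_e\psi(z)$ as $\sum_{u\in e}(\nabla_u\psi)(z^{\alpha_u})$, for suitable $\alpha_u\in\{0,1\}^e$. Applying~\eqref{eq:osc} to each $\nabla_u\psi$ gives
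\[
\Big\|\nabla_e\psi-\sum_{u\in e}\nabla_u\psi\Big\|^2=O\Big(\sum_{u,u'\in e,\ u\ne u'}\|\nabla_u\nabla_{u'}\psi\|^2\Big).
\]
On the other hand,
\[
\sum_{e\ni v}x_e\sum_{u\in e}\nabla_u\psi=\nabla_v\psi+\sum_ux_{uv}\nabla_u\psi=\nabla_v\psi+G_v^0-G_v^1.
\]
Solving for $\nabla_v\psi$, using convexity and summing over $v$, we get $\cI(\psi)=O(\cE(\psi)+\mathcal G+\mathcal K)$.

Since the $\Pi_u$ are commuting orthogonal projections, for $u\ne v$ we have
\[
t^2(1-t)^2\|\nabla_u\nabla_v\psi\|^2=\|\Pi_u\Pi_v\psi\|^2=\langle\Pi_v\psi,\Pi_u\psi\rangle.
\]
Also $\sum_ux_{uv}\Pi_u\psi=-tG_v^0-(1-t)G_v^1$. Cauchy--Schwarz now gives $\mathcal K=O(\sqrt{\cI(\psi)\,\mathcal G})$, and Claim~\ref{cl:1} follows.

\begin{claim}\label{cl:2}
$\mathcal G=O\big(\delta\,\cI(\psi)+\cE(\sqrt f)+\rho n/\delta^2+\rho n/s\big)$.
\end{claim}

Fix $v$ and $a$, and write $G=G_v^a$. We have $2\psi G=g\Phi-J$, where
\[
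\Phi(z)=\sum_ux_{uv}\one[z_u=a]\Big(\frac{g(z\oplus u)}{g(z)}-1\Big),\qquad
J(z)=\sum_ux_{uv}\one[z_u=a]\,(\nabla_u\psi(z))^2.
\]
By Lemma~\ref{lem:pointwise}, $J\le k\delta g+\bar\zeta$, where $\bar\zeta=\sum_ux_{uv}\zeta_u$. At points where $J\le2\bar\zeta$, Cauchy--Schwarz gives $G^2\le kJ\le2k\bar\zeta$. At all other points $J\le2k\delta g$, and so $G^2\le g\Phi^2/2+J^2/(2g)\le g\Phi^2+k\delta J$. Thus, everywhere,
\begin{equation}\label{eq:G}
G^2\le g\Phi^2+k\delta J+2k\bar\zeta.
\end{equation}

It remains to estimate $\E_Q[g\Phi^2]=\E\,\Phi(N)^2$. Since $g(z)=\E_Q[f(Y)\prod_u\kappa(Y_u,z_u)]$, Bayes' rule gives
\[
\Phi(N)=\E\Big[\sum_ux_{uv}\varphi_u\Bigm|N\Big],\qquad\text{where}\quad
\varphi_u=\one[N_u=a]\Big(\frac{\kappa(Y_u,1-a)}{\kappa(Y_u,a)}-1\Big).
\]
Given $Y$, the $\varphi_u$ are independent and have second moments $O(1/s)$. So $\sum_ux_{uv}\varphi_u$ has conditional variance $O(\rho/s)$. Moreover,
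\[
\E[\varphi_u\mid Y]=Q(a)\big(\kappa(Y_u,1-a)-\kappa(Y_u,a)\big)
\]
is a bounded function of $Y_u$ with $Q$-mean zero. By Lemma~\ref{lem:local}, the conditional mean of the sum has second moment $O(\rho)$. Jensen's inequality now gives $\E\,\Phi(N)^2=O(\rho/s)$. Taking $Q$-means in~\eqref{eq:G} and summing over $v$ and $a$ proves Claim~\ref{cl:2}.

\begin{claim}\label{cl:3}
$\cE(\psi)\le2\cE(\sqrt f)+O(s)\,\cI(\psi)$.
\end{claim}

Fix $e\in E^+$, and let $\phi$ be the square root of $\prod_{u\notin e}(I-s\Pi_u)f$. By~\eqref{eq:hell}, $\|\nabla_e\phi\|\le\|\nabla_e\sqrt f\|$. We obtain $\psi^2$ from $\phi^2$ by applying the noise on $e$, which resamples some coordinate with probability at most $(k+1)s$. So~\eqref{eq:hell} also gives
\[
|\psi-\phi|\le\sqrt{(k+1)s}\,\osc_e\phi.
\]
As $s\le\sigma$ is small, this implies $\osc_e\phi\le2\osc_e\psi$. Hence $|\nabla_e\psi|\le|\nabla_e\phi|+O(\sqrt s)\osc_e\psi$. Square this, take $Q$-means, apply~\eqref{eq:osc}, and sum over $e$ with weights $x_e$. This proves Claim~\ref{cl:3}.

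\medskip
Together, the three claims give
\[
\cI(\psi)\le O(\delta+s)\,\cI(\psi)+O\big(\cE(\sqrt f)+\rho n/\delta^2+\rho n/s\big).
\]
Choose the constant $\delta$ so small that the first term on the right is at most $\cI(\psi)/2$. The lemma follows.
\end{proof}

\section{Joining two halves}\label{sec:finish}

We can now bound the relative entropy of the covered set.

\begin{lemma}\label{lem:entropy}
We have $h(1/2)=O(\ell^{8k}\rho n)$.
\end{lemma}

\begin{proof}
Fix $t\in[1/4,1/2]$ and write $\cE=\cE(\sqrt{f_t})$. We estimate the integral in Lemma~\ref{lem:integral} in two ranges.

For $s\le s_0$, \eqref{eq:gamma} and~\eqref{eq:singletons} give $\cI(\sqrt{T_sf_t})\le\cI(\sqrt{f_t})\le2\cE/\eta$. This range contributes $O(s_0\ell\cE/\eta)=O(\ell^{-3}\cE)$. By Lemma~\ref{lem:key}, the range $s_0\le s\le\sigma$ contributes $O(\sigma\ell\cE+\ell^2\rho n)$. With Lemma~\ref{lem:heavy} and $\sigma=\ell^{-4}$, we obtain
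\[
h(t)=O\big(\ell^{-3}\cE+\ell^{8k}\rho n\big).
\]
For large $D$, it follows that $\cE\ge2\ell^2h(t)-O(\ell^{8k+2}\rho n)$. Lemma~\ref{lem:dissipation} then gives
\[
h'(t)\le-\ell^2h(t)+O(\ell^{8k+2}\rho n)\qquad\text{for }1/4\le t\le1/2.
\]
Every point has $Q_{1/4}$-measure at least $4^{-n}$, so $h(1/4)\le n\log4$. Hence
\[
h(1/2)\le e^{-\ell^2/4}\,n\log4+O(\ell^{8k}\rho n).
\]
The first term is $O(\rho n)$, since $\rho\ge1/D$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:pair} and~\ref{thm:half}]
Let $U$ be a uniformly random subset of $V$. Both $U$ and $V\setminus U$ have law $Q_{1/2}$. By Theorem~\ref{thm:marton} and Lemma~\ref{lem:entropy}, we can construct $U$ and two runs of the process on one probability space, so that the sets $Y$ and $Y'$ covered at time $1/2$ satisfy
\[
\E\big[\,|Y\triangle U|+|Y'\triangle(V\setminus U)|\,\big]\le\sqrt{2n\,h(1/2)}=O(\ell^{4k}n/B).
\]
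Let $X$ be the set of vertices lying in both of $Y,Y'$ or in neither. Every vertex of $X$ lies in $Y\triangle U$ or in $Y'\triangle(V\setminus U)$, so $\E|X|=O(\ell^{4k}n/B)$.

Take all edges of $H$ added in the first run, together with those added in the second run that are disjoint from $Y$. These edges form a matching. At most $|Y\cap Y'|$ edges of the second run have been discarded. So the matching misses at most $(k+1)|X|$ vertices, apart from vertices added as singletons in one of the runs.

In each run, a given singleton is added at rate at most $3\eta$ for time $1/2$. The expected number of singletons in the two runs is therefore at most $3\eta n$. Consequently, some outcome gives a matching whose leftover has size
\[
O(\ell^{4k}n/B+\eta n)=O(nB^{-1+\gamma}\ell^{c+4}).
\]
This is at most $nB^{-1+\gamma}\log^AD$. Since $\gamma=0$ in the setting of Theorem~\ref{thm:half}, both theorems follow.
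\end{proof}

\end{document}
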